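\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\nn}{\mathbf n}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Log-quasimodes on hypersurfaces]{Curvature and sharp restriction estimates for log-quasimodes on hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove logarithmic improvements of the restriction estimates of Burq, G\'erard and Tzvetkov and of Hu at and below the critical exponent $q_c=2n/(n-1)$. They hold for every smooth hypersurface in a compact manifold of nonpositive curvature and of any dimension $n\ge2$. In negative curvature we obtain the optimal gain $(\log\la)^{-1/2}$ for all $q\in(2,q_c]$. For surfaces, for locally symmetric spaces and for closed totally geodesic hypersurfaces we also reach $q=2$, and we obtain bounds in nonpositive curvature that are attained on flat tori.
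\end{abstract}

\maketitle

\section{Introduction and main results}

This paper asks how the curvature of a compact manifold affects the size of its eigenfunctions along a hypersurface. For large Lebesgue exponents the answer has been known for more than a decade. We treat the critical exponent and those below it, where concentration at points competes with concentration along geodesics tangent to the hypersurface. Our main result assumes nothing about the shape of the hypersurface.

We begin with the universal estimates. Let $(M,g)$ be a compact Riemannian manifold without boundary, of dimension $n\ge2$. Let $P=\sqrt{-\Delta_g}$, and let $\chi_I$ be the spectral projection of $P$ onto an interval $I$. Throughout, $\Sigma\subset M$ is a smooth compact embedded hypersurface, possibly with boundary, and
\begin{equation}
q_c=\frac{2n}{n-1}.
\end{equation}
Burq, G\'erard and Tzvetkov \cite{BGT} and Hu \cite{Hu} proved that for $\la\ge1$
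\begin{equation}\label{univ}
\|\chi_{[\la,\la+1]}f\|_{L^q(\Sigma)}\lesssim\la^{\mu(q)}\|f\|_{L^2(M)},\qquad
\mu(q)=\begin{cases}\frac{n-1}4-\frac{n-2}{2q},&2\le q\le q_c,\\[2pt]
\frac{n-1}2-\frac{n-1}q,&q_c\le q\le\infty.\end{cases}
\end{equation}
See also \cite{GS,Tacy,Tataru}. For $q\ge q_c$ these bounds are attained, on any $M$ and $\Sigma$, by functions that focus at a point. For $q\le q_c$ they are attained by Gaussian beams whenever $\Sigma$ contains a geodesic segment. Any gain from the curvature of $M$ therefore requires shorter intervals. Since we can follow the wave group only up to the Ehrenfest time, we use intervals of length $(\log\la)^{-1}$.

For these intervals and nonpositive curvature, Chen \cite{Chen} obtained a gain of $(\log\la)^{-1/2}$ when $q>q_c$, building on B\'erard \cite{Berard}. The range $q\le q_c$ has been studied mainly for special curves on surfaces. For geodesics and $q=q_c=4$, Chen and Sogge \cite{CS} obtained a qualitative improvement. Xi and Zhang \cite{XZ} made it quantitative, and Blair \cite{Blair} reached $(\log\la)^{-1/4}$. Blair and Sogge \cite{BSTop} treated geodesics with $q=2$, and Park \cite{Park} treated curves of nonvanishing geodesic curvature. When $n\ge3$, power gains for $q<q_c$ are available if $\Sigma$ has definite second fundamental form \cite{Hu}. As far as we know, no improvement valid for general hypersurfaces has been obtained in these dimensions for any $q\le q_c$. Recent work on the neighboring problems of norms over $M$, over tubes, and over submanifolds of codimension two includes \cite{Zhang,Blair2,WZ}.

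Our main result is the following.

\begin{theorem}\label{thm1}
Let $n\ge2$, $2<q\le q_c$ and $\la\gg1$. If all the sectional curvatures of $M$ are nonpositive, then
\begin{equation}\label{nonpos}
\|\chi_{[\la,\la+(\log\la)^{-1}]}f\|_{L^q(\Sigma)}\le C\la^{\mu(q)}(\log\la)^{-\frac{n-1}2(\frac12-\frac1q)}\|f\|_{L^2(M)}.
\end{equation}
If they are all negative, then
\begin{equation}\label{neg}
\|\chi_{[\la,\la+(\log\la)^{-1}]}f\|_{L^q(\Sigma)}\le C\la^{\mu(q)}(\log\la)^{-1/2}\|f\|_{L^2(M)}.
\end{equation}
The constant depends on $M$, $\Sigma$ and $q$.
\end{theorem}

In particular these bounds hold for every eigenfunction of frequency $\la$. The estimate \eqref{neg} is optimal at $q=q_c$ for every $\Sigma$. It is optimal for $q<q_c$ whenever $\Sigma$ contains a geodesic segment. Chen's theorem covers $q>q_c$, and also all $q>2$ in higher codimension. Thus Theorem \ref{thm1} completes the following picture: in negative curvature, the universal restriction bound improves by $(\log\la)^{-1/2}$ for \emph{every} submanifold and \emph{every} $q>2$.

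In several important cases we can include $q=2$ and replace \eqref{nonpos} by a sharp estimate.

\begin{theorem}\label{thm2}
Let $M$ have nonpositive sectional curvatures. Suppose that $n=2$, or that $M$ is locally symmetric, or that $\Sigma$ is closed and totally geodesic. Then
\begin{equation}\label{flat}
\|\chi_{[\la,\la+(\log\la)^{-1}]}f\|_{L^q(\Sigma)}\le C\bigl(\la(\log\la)^{-1}\bigr)^{\mu(q)}\|f\|_{L^2(M)},\qquad 2\le q\le q_c.
\end{equation}
If the curvatures are negative, then \eqref{neg} also holds for $q=2$.
\end{theorem}

The bound \eqref{flat} is attained on flat tori. Theorem \ref{thm2} applies to arbitrary hypersurfaces in flat and hyperbolic manifolds. We have not proved it for arbitrary hypersurfaces in variable curvature when $n\ge3$, and \S4 describes the obstacle.

The plan of the proof comes from Huang and Sogge \cite{HS}, who found the sharp bounds for norms over $M$. Their key idea has two parts. First, the quasimode is decoupled without loss into microlocal pieces measured in $\ell^q_\nu L^q_x$. Second, all the pieces are estimated together by a $TT^*$ argument, with a dyadic decomposition in time followed by interpolation. We also use the height splitting of \cite{Sogge,BSLog}, which adapts an argument of Bourgain \cite{Bourgain}, and the count of deck transformations from \cite{BSTop}.

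Two further ingredients are needed on a hypersurface. The first concerns decoupling. It rests on Lee's bilinear theorem \cite{Lee}, which is an estimate over $M$ and says nothing about a fixed set of measure zero. We show that, up to a power gain, the trace of a quasimode does not change when $\Sigma$ is moved by slightly less than $\la^{-1/2}$. We can then replace $\Sigma$ by a parallel hypersurface on which Lee's estimate is favorable. Our cutoffs are Fourier multipliers on $\Sigma$, so they never have to be commuted with the long-time wave group.

The second ingredient concerns $q=2$. When $n\ge3$, a geodesic may be tangent to $\Sigma$ twice, with normals that are orthogonal after parallel transport. Dispersion between these two passages then gives no decay in $L^2(\Sigma)$. We avoid such pairs by sorting the passages into finitely many classes before forming $TT^*$.

In \S2 we prove the estimates for $q>2$, assuming a local decoupling inequality and, for Theorem \ref{thm2}, the $L^2$ estimates. In \S3 we prove the $L^2$ estimates and discuss sharpness. In \S4 we state what remains open. The local harmonic analysis is in the appendix.

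\section{Proving log-quasimode estimates on hypersurfaces}

By a partition of unity we may work in a small Fermi chart $x=(x',x_n)$. There $\Sigma\subset\{x_n=0\}$, we have $|\xi|_g^2=|\xi'|_g^2+\xi_n^2$, and the metric is nearly Euclidean. Fix a real $\eta\in C_0^\infty(\R^{n-1})$ supported near the origin, and put
\[
R_af(x')=\eta(x')f(x',a),\qquad R=R_0.
\]
The bounds \eqref{univ} are uniform for the hypersurfaces $\{x_n=a\}$. Adding up unit bands gives
\begin{equation}\label{band}
\|R_a\,m(P)\|_{2\to q}\lesssim\la^{\mu(q)}\quad\text{if }|m(\tau)|\lesssim_K(1+|\tau-\la|)^{-K}\text{ for all }K.
\end{equation}

We write $h=\la^{-1}$. A term is \emph{negligible} if it is $O(\la^{-K})$, with $K$ as large as we need, in all the norms that occur. A \emph{microlocal cutoff at scale $\theta$} is a semiclassical pseudodifferential operator whose symbol has derivatives of order $j$ that are $O(\theta^{-j})$.

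Choose a real even Schwartz function $\rho$ with $\rho(0)=1$ and $\operatorname{supp}\hat\rho\subset[-\frac12,\frac12]$. Set
\[
\rho_\la=\rho(T(\la-P)),\qquad T=c_0\log\la.
\]
The constant $c_0>0$ is always chosen last. Thus each of the finitely many factors $e^{CT}$ below is as small a power of $\la$ as we wish. By orthogonality, it suffices to estimate $Ru$, where
\[
u=\rho_\la f,\qquad\|f\|_2=1.
\]

Let $\Psi=\rho^2$, and let $\beta\in C_0^\infty((\frac12,2))$ satisfy $\sum_j\beta(2^{-j}t)=1$ for $t>0$. For dyadic $N\ge2$ put
\[
G_N=\frac1\pi\int\beta(|t|/N)\,\hat\Psi(t/T)\,e^{it\la}\cos(tP)\,dt.
\]
Define $L$ in the same way, with $1-\sum_{N\ge2}\beta(|t|/N)$ in place of $\beta(|t|/N)$. Then $G_N=0$ for $N>2T$, and as self-adjoint operators
\begin{equation}\label{dyadic}
T\rho_\la^2\le T\Psi(T(\la-P))+T\Psi(T(\la+P))=L+\sum_{2\le N\le2T}G_N.
\end{equation}
The multiplier of $L$ is as in \eqref{band}. That of $G_N$ is $O(N(1+N|\tau-\la|)^{-K})$. Hence
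\begin{equation}\label{easy}
\|RLR^*\|_{q'\to q}\lesssim\la^{2\mu(q)},\qquad\|RG_NR^*\|_{2\to2}\lesssim\la^{1/2}N.
\end{equation}

The curvature assumptions enter through the Hadamard parametrix; see \cite{Berard,Hangzhou,Blair}. Let $X$ be the universal cover, $d$ its distance function and $\Gamma$ the deck group. Let $G_N^X$ be the analog of $G_N$ on $X$. Then $G_N(x,y)=\sum_{\alpha\in\Gamma}G_N^X(x,\alpha y)$, and there are $O(e^{CT})$ nonzero terms. Modulo a negligible error,
\begin{equation}\label{hadamard}
G_N^X(x,y)=\la^{\frac{n-1}2}\sum_\pm e^{\pm i\la d(x,y)}a_\pm(x,y),\qquad|a_\pm|\lesssim|\det B|^{-1/2}.
\end{equation}
Here $B$ is the endpoint value of the matrix of normal Jacobi fields along the geodesic from $y$ to $x$, with initial value $0$ and initial derivative $I$. The amplitudes are supported where $N/4\le d\le4N$. In that region, the derivatives of $a_\pm$ and $d$ of any fixed order are $O(e^{CT})$. By comparison, $|a_\pm|\lesssim w(N)$, where
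\begin{equation}\label{w}
w(N)=\begin{cases}N^{-\frac{n-1}2}&\text{in nonpositive curvature},\\ e^{-cN}&\text{in negative curvature}.\end{cases}
\end{equation}

\subsection{High floor estimates on $\Sigma$}

Given $\e_1>0$, let
\[
H=\la^{\frac{n-1}4+\e_1},\qquad A_+=\{x':|Ru(x')|\ge H\},\qquad A_-=\R^{n-1}\setminus A_+.
\]
We claim that, in nonpositive curvature,
\begin{equation}\label{floor}
\|Ru\|_{L^{q_c}(A_+)}\lesssim\la^{\mu(q_c)}T^{-1/2}.
\end{equation}
Choose $F$ supported in $A_+$, with $\|F\|_{q_c'}=1$, so that $\langle Ru,F\rangle$ equals the left side. The kernel of $\sum_NG_N$ is $O(\la^{\frac{n-1}2}e^{CT})$. So \eqref{dyadic}, \eqref{easy} and H\"older's inequality give
\[
\|Ru\|^2_{L^{q_c}(A_+)}\le\|\rho_\la R^*F\|_2^2\lesssim T^{-1}\la^{2\mu(q_c)}+\la^{\frac{n-1}2}e^{CT}|A_+|^{2/q_c}.
\]
By Chebyshev's inequality, the last term is at most $\la^{-2\e_1}e^{CT}\|Ru\|^2_{L^{q_c}(A_+)}$. It can be absorbed if $c_0$ is small, and this proves \eqref{floor}.

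\subsection{High ceiling estimates on $\Sigma$}

Let $\theta=\la^{-\e_0}$ with $0<\e_0\le\frac1{10}$. Fix a real $\beta_1\in C_0^\infty((-1,1)^{n-1})$ whose integer translates sum to one. Define the Fourier multipliers
\[
Q_\nu=\beta_1\bigl(\theta^{-1}(hD_{x'}-\nu)\bigr),\qquad\nu\in\theta\Z^{n-1},\ |\nu|\le2,
\]
and put $u_\nu=Q_\nu Ru$. Then $Ru-\sum_\nu u_\nu$ is negligible. The convolution kernels of the $Q_\nu$ are uniformly bounded in $L^1$. Interpolating with Plancherel's theorem, and then using duality, we get
\begin{equation}\label{orth}
\|Q_\nu F\|_{\ell^q_\nu L^q}\lesssim\|F\|_q,\qquad\Bigl\|\sum_\nu Q_\nu F_\nu\Bigr\|_{q'}\lesssim\|F_\nu\|_{\ell^{q'}_\nu L^{q'}},\qquad2\le q\le\infty.
\end{equation}

The following decoupling inequality holds on every compact manifold. We prove it in the appendix.

\begin{proposition}\label{dec}
Let $2<q<q_c$. There are $\e_0,\kappa>0$ such that, pointwise on $\R^{n-1}$,
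\[
|Ru|\lesssim\max_\nu|u_\nu|+F_{\rm far},\qquad\text{where }\|F_{\rm far}\|_q\lesssim\la^{\mu(q)-\kappa}.
\]
\end{proposition}

To estimate the $u_\nu$ we need a global kernel bound.

\begin{lemma}\label{kernel}
If $c_0$ is small, depending on $\e_0$, then uniformly in $\nu$, $x'$ and $y\in M$,
\[
|(Q_\nu RG_N)(x',y)|\lesssim\la^{\frac{n-1}2}Nw(N).
\]
\end{lemma}

\begin{proof}
Only points $x'$ near the support of $\eta$ matter. Lift $x=(x',0)$ to $X$, and apply $Q_\nu R$ to the term \eqref{hadamard} that corresponds to $\alpha$. The result is always $O(\la^{\frac{n-1}2}w(N))$.

The kernel of $Q_\nu$ is negligible outside a ball of radius $\la^{-1/2}$. On such a ball, $\nabla d(\cdot,\alpha y)$ varies by much less than $\theta$. Integration by parts therefore shows that the result is negligible unless
\[
|\pm\nabla_{x'}d(x,\alpha y)-\nu|\le C\theta
\]
for one choice of sign.

A unit covector is determined, up to the sign of $\xi_n$ and an error $O(\theta^{1/2})$, by knowing $\xi'$ to within $O(\theta)$. So the geodesics from $x$ to the remaining points $\alpha y$ start in one of $O(1)$ caps of radius $O(\theta^{1/2})$. The curvature is bounded below, and we may assume $\theta^{1/2}e^{CT}\le1$. These points then lie within distance $O(1)$ of $O(1)$ fixed geodesic segments of length $4N$. Since the orbit $\Gamma y$ is uniformly separated, there are $O(N)$ of them.
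\end{proof}

We can now run the $TT^*$ argument of \cite{HS} on $\Sigma$.

\begin{proposition}\label{TT}
Suppose that $\|RG_NR^*\|_{2\to2}\lesssim\la^{1/2}N^b$ for $2\le N\le2T$. Let $2<q\le q_c$ and $s=1-2/q$. Then
\[
\|u_\nu\|^2_{\ell^q_\nu L^q}\lesssim T^{-1}\la^{2\mu(q)}\Bigl(1+\sum_{2\le N\le2T}N^{(1-s)b}\bigl(Nw(N)\bigr)^s\Bigr).
\]
\end{proposition}

\begin{proof}
For an operator $G$ on $M$, let
\[
(W_GF)_\nu=\sum_{\nu'}Q_\nu RGR^*Q_{\nu'}F_{\nu'}.
\]
By duality and \eqref{dyadic}, the left side in the proposition is at most $T^{-1}$ times the sum of the $\ell^{q'}L^{q'}\to\ell^qL^q$ norms of $W_L$ and of the $W_{G_N}$. By \eqref{easy} and \eqref{orth}, the norm of $W_L$ is $O(\la^{2\mu(q)})$. Our hypothesis, \eqref{orth} and Lemma \ref{kernel} give
\[
\|W_{G_N}\|_{\ell^2L^2\to\ell^2L^2}\lesssim\la^{1/2}N^b,\qquad\|W_{G_N}\|_{\ell^1L^1\to\ell^\infty L^\infty}\lesssim\la^{\frac{n-1}2}Nw(N).
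\]
Interpolate, and note that $\frac{1-s}2+\frac{s(n-1)}2=2\mu(q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{easy} we may take $b=1$. In negative curvature the dyadic sum in Proposition \ref{TT} is $O(1)$, because $s>0$. In nonpositive curvature it is $O(T^{1-s(n-1)/2})$, because $s\le1/n$. So $\|u_\nu\|_{\ell^q_\nu L^q}$ satisfies the bounds \eqref{neg} and \eqref{nonpos}, respectively. For $q<q_c$ the theorem now follows from Proposition \ref{dec}.

For the critical exponent, apply Proposition \ref{dec} with any fixed $q\in(2,q_c)$, and take $\e_1=\kappa/2$. On $A_-$ we have
\[
|Ru|\lesssim\max_\nu|u_\nu|+\min(F_{\rm far},H).
\]
We have just estimated the first term in $L^{q_c}$. For the second, we use the identity $q\mu(q)=\frac{q(n-1)}4-\frac{n-2}2$ to obtain
\[
\|\min(F_{\rm far},H)\|_{q_c}^{q_c}\le H^{q_c-q}\|F_{\rm far}\|_q^q\lesssim\la^{q_c\mu(q_c)+\e_1(q_c-q)-q\kappa}\le\la^{q_c\mu(q_c)-\kappa}.
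\]
Together with \eqref{floor}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The case $q=2$ is Proposition \ref{L2} below. That proposition also gives
\[
\|R\chi_{[\tau,\tau+1/N]}\|_{2\to2}^2\lesssim(\la/N)^{1/2}\quad\text{for }\tau\approx\la,\ N\le2T.
\]
Split the multiplier of $G_N$ into intervals of length $1/N$. We find that $b=\frac12$ is allowed in Proposition \ref{TT}. The summand there becomes $N^{1-2\mu(q)}$. Since $\mu(q)<\frac12$, it follows that $\|u_\nu\|_{\ell^q_\nu L^q}\lesssim(\la/T)^{\mu(q)}$. The rest of the preceding proof is unchanged.
\end{proof}

\section{$L^2$ estimates and sharpness}

Put $D(T)=T^{1/2}$ in nonpositive curvature, and $D(T)=1$ in negative curvature.

\begin{proposition}\label{L2}
Under the hypotheses of Theorem \ref{thm2}, there is $c_0>0$ such that
\[
\|R\chi_{[\la,\la+1/T]}\|_{2\to2}^2\lesssim\la^{1/2}T^{-1}D(T),\qquad1\le T\le c_0\log\la.
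\]
\end{proposition}

The proof occupies the next two subsections. Only the second uses the special hypotheses of Theorem \ref{thm2}.

\subsection{Reduction to a thin tube in the universal cover}

Let $U(t)=e^{-itP}$, and let $\Phi_t$ be the geodesic flow. Suppose that $f$ has spectrum in $[\la,\la+1/T]$ and $\|f\|_2=1$. Then
\[
f=T^{-1}\int k(t/T)e^{it\la}U(t)f\,dt
\]
for a fixed Schwartz function $k$. By the Schwarz inequality and unitarity, it suffices to show that for all such $f$
\begin{equation}\label{time}
\int_0^T\|RU(t)f\|_2^2\,dt\lesssim\la^{1/2}D(T).
\end{equation}

Take $\theta=\la^{-1/10}$. Let $A_\iota=\psi_\iota(x')Q_\nu$, where $\psi_\iota$ runs over a smooth partition of unity adapted to cubes of side $\theta$. Then $\sum_\iota\|A_\iota F\|_2^2\lesssim\|F\|_2^2$. The reverse inequality holds for $F=RU(t)f$, up to a negligible error.

Call $\iota$ \emph{glancing} if $||\nu|_g-1|\le C\theta$ on its cube, with $C$ large. If $\iota$ is not glancing, then $A_\iota R$ is negligible on the part of $U(t)f$ with $|\xi_n|\le2\theta$. This is because $U(t)f$ is microlocalized where $|\xi|_g=1+O(\theta)$. By Lemma \ref{trace} in the appendix, these indices together contribute $O(T\la^{1/2-1/40})$ to \eqref{time}. If $\iota$ is glancing, then up to a negligible error $A_\iota RU(t)f$ depends only on the part of $U(t)f$ within $O(\theta^{1/2})$ of a unit covector $z_\iota$ tangent to $\Sigma$.

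Cover $S^*M$ by boundedly overlapping balls $Z$ of radius $\theta^{1/4}$. Let $\Pi_Z$ be microlocal cutoffs at this scale, equal to one on $2Z$ and supported in $3Z$. Put $f_Z=\Pi_Zf$, so that $\sum_Z\|f_Z\|_2^2\lesssim1$. For each glancing $\iota$ and each $t\in[0,T]$, choose a ball $Z$ containing $\Phi_{-t}z_\iota$. We may assume that $e^{CT}\le\theta^{-1/100}$. Egorov's theorem up to logarithmic times \cite[\S11.4]{Zworski} then gives $A_\iota RU(t)f=A_\iota RU(t)f_Z$, modulo a negligible error.

Let $\delta=\theta^{1/5}$. Let $E_Z$ be the set of $t\in[0,T]$ for which $\Phi_t$ carries the center of $Z$ to within $\delta$ of a unit covector tangent to $\Sigma$ over $\operatorname{supp}\eta$. Grouping the indices $\iota$ according to $Z$, we get, up to a negligible error,
\[
\sum_{\iota\text{ glancing}}\|A_\iota RU(t)f\|_2^2\lesssim\sum_Z\mathbf 1_{E_Z}(t)\|RU(t)f_Z\|_2^2.
\]

Fix $Z$. Lift the geodesic through its center to a geodesic $\gamma$ in $X$, and lift $f_Z$ to a function $\tilde f$ concentrated near $\gamma(0)$. Up to negligible errors, $U(t)f_Z$ is the periodization of $e^{-itP_X}\tilde f$, which is concentrated within $\delta$ of $\gamma(t)$. Let $\tilde\Sigma$ be the preimage in $X$ of $\operatorname{supp}\eta\times\{0\}$, and put
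\[
\cS=\bigcup_{t\in E_Z}\{x\in\tilde\Sigma:d(x,\gamma(t))\le2\delta\}.
\]
We need to show that
\[
\int_0^T\|e^{-itP_X}\tilde f\|^2_{L^2(\cS)}\,dt\lesssim\la^{1/2}D(T)\|\tilde f\|_2^2,
\]
again up to a negligible error. Insert a weight at scale $T$ with compactly supported Fourier transform, and apply Plancherel's theorem in $t$. It then suffices to prove
\begin{equation}\label{tube}
T\,\|\rho(T(\tau-P_X))\|^2_{L^2(X)\to L^2(\cS)}\lesssim\la^{1/2}D(T),\qquad\tau\approx\la.
\end{equation}
To simplify the notation we take $\tau=\la$.

\subsection{Sorting the passages}

Use Fermi coordinates $(t,y)\in\R\times\R^{n-1}$ along $\gamma$, defined by a parallel orthonormal frame. Since $\Sigma$ is embedded, each nonempty slice $\cS_t$ of $\cS$ lies in a single sheet of $\tilde\Sigma$. That sheet makes an angle $O(\delta)$ with $\gamma'(t)$. So there is a unit vector $\nn(t)\in\R^{n-1}$, measurable in $t$, such that $\cS_t$ lies in a graph over a ball of radius $O(\delta)$ in $\nn(t)^\perp$. The graph has slope $O(\delta)$ and bounded higher derivatives. Surface measure on $\cS$ is comparable to $dt$ times Lebesgue measure on $\nn(t)^\perp$.

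Let $B(t,s)$ be the Jacobi matrix along $\gamma$ with $B(s,s)=0$ and $\partial_tB(s,s)=I$. Put $j(t)=t$ in nonpositive curvature, and $j(t)=e^{ct}$ in negative curvature. We claim that the times can be divided into $O(1)$ measurable classes such that
\begin{equation}\label{pair}
|\langle B(t,s)\nn(s),\nn(t)\rangle|\gtrsim j(t-s)\quad\text{if }t-s\ge\tfrac14\text{ and }t,s\text{ are in the same class}.
\end{equation}

If $n=2$ or $M$ is locally symmetric, we can choose the parallel frame so that the curvature operator along $\gamma$ is diagonal. Then $B=\operatorname{diag}(b_i)$, and $b_i(t,s)\gtrsim j(t-s)$ by comparison. Classify $t$ by the signs of the coordinates of $\nn(t)$ and by the index of a coordinate of largest modulus. Within a class, every term of $\sum_ib_i\nn_i(s)\nn_i(t)$ is nonnegative, and one of them is $\gtrsim j(t-s)$.

Suppose instead that $\Sigma$ is closed and totally geodesic, and that $E_Z$ is nonempty. Then $\gamma$ stays within $O(\delta e^{CT})$ of a geodesic in a lift of $\Sigma$. Along that geodesic the unit normal is parallel, and it is an eigenvector of the curvature operator. So, up to a sign and an error $O(\delta e^{CT})$, the pairing in \eqref{pair} is a solution of a scalar Jacobi equation. Thus \eqref{pair} holds with a single class.

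It is enough to prove \eqref{tube} with $\cS$ replaced by the union $\cS'$ of the slices in one class. By \eqref{dyadic} on $X$, we must bound $L^X+\sum_NG_N^X$ on $L^2(\cS')$. The estimate \eqref{band} uses only the short-time wave kernel, so it holds uniformly for each lift of our piece of $\Sigma$. The kernel of $L^X$ is supported within a bounded distance of the diagonal. Hence $L^X$ has norm $O(\la^{1/2})$ on $L^2(\cS')$.

Next consider \eqref{hadamard} as an operator from $\cS_s$ to $\cS_t$, with $t>s$. On the axis $\gamma$, the mixed Hessian of $d$ in the transverse variables is $-B(t,s)^{-1}$. By the cofactor formula, its restriction to $\nn(s)^\perp\times\nn(t)^\perp$ has determinant of modulus
\[
\Delta=\frac{|\langle B(t,s)\nn(s),\nn(t)\rangle|}{|\det B(t,s)|}.
\]
By \eqref{pair}, the singular values of this restriction lie between $e^{-CT}$ and $e^{CT}$. The mixed Hessian in the graph coordinates differs from it by $O(\delta e^{CT})$.

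Make a linear change in one set of variables so that the restricted Hessian becomes the identity. Then dilate balls of radius $\delta e^{CT}$ to unit size. Apart from terms that depend on one set of variables only, the phase is now a small smooth perturbation of the inner product. The amplitude, multiplied by $|\det B(t,s)|^{1/2}$, has bounded derivatives. We apply H\"ormander's $L^2$ theorem \cite{Hormander} in $n-2$ variables and undo the changes of variables. The norm of the operator from $\cS_s$ to $\cS_t$ is then bounded by a constant times
\[
\la^{\frac{n-1}2}|\det B(t,s)|^{-1/2}\,\la^{-\frac{n-2}2}\Delta^{-1/2}\lesssim\la^{1/2}j(t-s)^{-1/2}.
\]
When $n=2$ the slices are points, and this is just the size of the kernel. The case $t<s$ is symmetric.

For given $t$ and $s$, only $O(1)$ values of $N$ occur. Schur's test in $(t,s)$ therefore bounds $\sum_NG_N^X$ on $L^2(\cS')$ by a constant times
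\[
\la^{1/2}\int_{1/4}^{9T}j(t)^{-1/2}\,dt\lesssim\la^{1/2}D(T).
\]
This proves \eqref{tube} and Proposition \ref{L2}.\qed

\subsection{Sharpness}

A unit interval near $\la$ is covered by $O(\log\la)$ logarithmic ones. By the Schwarz inequality,
\[
\|\chi_{[\la,\la+1]}\|_{L^2(M)\to L^q(\Sigma)}\lesssim(\log\la)^{1/2}\sup_{\tau\in[\la,\la+1]}\|\chi_{[\tau,\tau+(\log\tau)^{-1}]}\|_{L^2(M)\to L^q(\Sigma)}.
\]
So the constant in \eqref{neg} cannot be replaced by $o(1)$ whenever \eqref{univ} is sharp. As recalled in \S1, this is always the case at $q_c$. It is also the case for $q<q_c$ if $\Sigma$ contains a geodesic segment.

For \eqref{flat}, take $M=\R^n/2\pi\Z^n$ and $\Sigma=\{x_n=0\}$. Let $\la$ be an integer, let $K=(\la/\log\la)^{1/2}$, and put
\[
f(x)=e^{i\la x_1}\sum_{k\in\Z^{n-1},\ |k|\le K}e^{ik\cdot(x_2,\dots,x_n)}.
\]
The spectrum of $f$ lies in $[\la,\la+(\log\la)^{-1}]$, and $\|f\|_2\approx K^{(n-1)/2}$. Also $|f|\gtrsim K^{n-1}$ where $|(x_2,\dots,x_n)|\le c/K$. Therefore
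\[
\|f\|_{L^q(\Sigma)}\gtrsim K^{\frac{n-1}2-\frac{n-2}q}\|f\|_2=(\la/\log\la)^{\mu(q)}\|f\|_2.
\]

\section{Some remaining problems}

We expect the conclusions of Theorem \ref{thm2} to hold for every hypersurface in every compact manifold of nonpositive curvature. By \S2, only the case $q=2$ is missing, for all $1\le T\le c_0\log\la$. By \S3.1, this reduces to the estimate \eqref{tube} in a single thin tube.

The obstacle is \eqref{pair}. In variable curvature the matrices $B(t,s)$ need not be simultaneously diagonal. We do not know whether the pairs of times at which the pairing is small can then be separated into boundedly many classes. For a general hypersurface in such a manifold, with $n\ge3$, we obtain no gain at $q=2$.

It would also be interesting to obtain power gains for eigenfunctions in negative curvature. By \S3.3, wherever \eqref{univ} is sharp this would require spectral intervals much shorter than $(\log\la)^{-1}$.

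\section{Appendix: Traces and bilinear estimates near a hypersurface}

Here we prove Proposition \ref{dec}. No curvature assumption is used. We only need $u$ to satisfy $\|(1+|P-\la|)^Ku\|_2\lesssim_K1$ for every $K$.

We first recall the standard reduction to an evolution equation \cite{KTZ,Tacy}. Let $(x_0,\xi_0)\in S^*M$ lie over our chart, with the last component of $\xi_0$ at most $\frac12$ in modulus. After a rotation in $x'$, write
\[
x=(t,y),\quad y=(x_2,\dots,x_n),\qquad\xi=(\xi_1,\zeta),\quad\zeta=(\xi_2,\dots,\xi_n).
\]
The rotation is chosen so that, near $(x_0,\xi_0)$, the surface $|\xi|_g=1$ is a graph $\xi_1=p(x,\zeta)$ with $\partial_\zeta^2p$ negative definite. Extend $p$ to a real compactly supported symbol. Let $E(t)$ be the unitary solution operator for $hD_t-p^w(t,y,hD_y)$, with $E(t_0)=I$, where $x_0=(t_0,y_0)$. Its bicharacteristics near $(x_0,\xi_0)$ are reparametrized geodesics. Because we use Fermi coordinates, they satisfy
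\begin{equation}\label{speed}
|\dot x_n|\approx|\xi_n|.
\end{equation}

Suppose that $v$ is microlocalized near $(x_0,\xi_0)$. Factoring the symbol and using Duhamel's formula, we obtain, modulo negligible errors,
\begin{equation}\label{duhamel}
v(t)=\int\mathbf 1_{s<t}\,E(t)g_s\,ds,\qquad\int\|g_s\|_2\,ds\lesssim\|v\|_2+\|(P-\la)v\|_2.
\end{equation}
Here $g_s$ is microlocalized on the bicharacteristics that meet the microsupport of $v$.

We also use the dispersive estimate for traces from \cite[\S4]{Tacy}. For data microlocalized near $(y_0,\zeta_0)$ and $t,s$ near $t_0$, the operator $E(t)E(s)^*$ maps $L^2(\{x_n=a\})$ to itself with norm $O((\la/|t-s|)^{1/2})$. By $TT^*$ and Young's inequality, for such data $g$ and any short interval $J$,
\begin{equation}\label{short}
\sup_a\int_J\|E(t)g\|^2_{L^2(\{x_n=a\})}\,dt\lesssim\la^{1/2}|J|^{1/2}\|g\|_2^2.
\end{equation}

\subsection{Moving the hypersurface}

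Fix a cutoff $\psi$ to the chart that equals one near $\operatorname{supp}\eta\times\{0\}$. Fix also $m\in C_0^\infty((-2,2))$ equal to one on $[-1,1]$, and put
\[
u^\Lambda=m(D_n/\Lambda)(\psi u).
\]
The next lemma says that only very small normal frequencies can saturate the $L^2$ restriction bound. Related estimates near glancing appear in \cite{Tataru,Galkowski}.

\begin{lemma}\label{trace}
Let $0<\e<\frac14$. Then
\begin{align}
\sup_a\|R_a(\psi u-u^\Lambda)\|_2&\lesssim\la^{\frac14-\frac\e8}&&\text{if }\Lambda\ge\la^{\frac12+\e},\label{high}\\
\|R_au-R_0u\|_2&\lesssim\la^{\frac14-\frac\e8}&&\text{if }|a|\le\la^{-\frac12-2\e}.\label{move}
\end{align}
\end{lemma}

\begin{proof}
The operator $I-m(D_n/\Lambda)$ is convolution in $x_n$ with a measure of bounded mass. Split $\psi u$ into finitely many pieces using microlocal cutoffs at scale one. For a piece on which $|\xi_n|\ge\frac14$, we take $x_n$ as the evolution variable. The energy estimate then bounds all of its traces by $O(1)$.

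For the other pieces we use \eqref{duhamel}. It suffices to prove \eqref{high} with $\psi u$ replaced by $E(t)g$, where $g$ is microlocalized near $(y_0,\zeta_0)$ and $\|g\|_2=1$. Put
\[
\sigma=\e/6,\qquad r=\la^{-\frac12+\sigma},\qquad\omega=\la^{-\frac12+\e}.
\]
Expand $g$ in normalized coherent states:
\[
g=\int\langle g,e_z\rangle e_z\,d\tilde z,\qquad d\tilde z=(2\pi h)^{-(n-1)}dz.
\]
Up to a negligible error, $z$ ranges over a small neighborhood of $(y_0,\zeta_0)$. The function $E(t)e_z$ is microlocalized within distance $r$ of the bicharacteristic through $z$. Let $F_z(t)$ be $x_n-a$ evaluated along that bicharacteristic. By \eqref{speed}, the trace of $(I-m(D_n/\Lambda))E(t)e_z$ on $\{x_n=a\}$ is negligible unless
\begin{equation}\label{cross}
|F_z(t)|\le2r\quad\text{and}\quad|F_z'(t)|\ge c\,\omega.
\end{equation}

We claim that the set of such $t$ is covered by $O(\la^\sigma)$ intervals of length $r/\omega$. The derivatives of $F_z$ are bounded uniformly in $z$. So on each interval of length $\la^{-\sigma}$, a Taylor polynomial $\pi$ of degree $O(1/\sigma)$ approximates $F_z$ to within $O(\la^{-2})$ in $C^1$. The set where $|\pi|\le3r$ and $|\pi'|\ge c\,\omega/2$ has $O(1/\sigma)$ components. On each component $\pi$ is monotone, so each has length $O(r/\omega)$. This proves the claim.

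Now partition the time interval into intervals $J$ of length $r/\omega$. Let $Z_J$ be the set of $z$ for which \eqref{cross} holds at some $t\in J$, and put
\[
g_J=\int_{Z_J}\langle g,e_z\rangle e_z\,d\tilde z.
\]
By the claim, each $z$ lies in $O(\la^\sigma)$ of the sets $Z_J$. Hence
\[
\sum_J\|g_J\|_2^2\le\sum_J\int_{Z_J}|\langle g,e_z\rangle|^2\,d\tilde z\lesssim\la^\sigma.
\]
On $J$ we may replace $g$ by $g_J$ with a negligible error. By \eqref{short}, the square of the norm in \eqref{high} is therefore at most a constant times
\[
\la^{\frac12}(r/\omega)^{\frac12}\la^\sigma=\la^{\frac12-\frac\e4}.
\]
This proves \eqref{high}.

For \eqref{move}, take $\Lambda=\la^{1/2+\e}$. By Bernstein's inequality in $x_n$ and \eqref{band},
\[
\|R_au^\Lambda-R_0u^\Lambda\|_2\lesssim|a|\,\Lambda\sup_b\|R_b(\psi u)\|_2\lesssim\la^{\frac14-\e}.
\]
Combine this with \eqref{high}.
\end{proof}

\subsection{A bilinear estimate in the ambient space}

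We use the following special case of Lee's theorem \cite[Theorem 1.1]{Lee}. As in \cite[\S5.2]{HS}, we rely on its stability under small perturbations of the phase.

Let $A$ range over a compact set of definite symmetric $(n-1)\times(n-1)$ matrices. Let $\varphi(s,z,\vartheta)$ range over a bounded subset of $C^\infty$, sufficiently close to $z\cdot\vartheta+s\langle A\vartheta,\vartheta\rangle$. Put
\[
T_ig=\int e^{i\tau\varphi}\alpha_i\,g\,d\vartheta,\qquad i=1,2.
\]
Here the amplitudes $\alpha_i$ lie in a bounded subset of $C_0^\infty$, and their $\vartheta$-supports are at distance at least $\frac14$ from each other. Then, for every $\e>0$ and $\tau\ge1$,
\begin{equation}\label{lee}
\|T_1g_1\,T_2g_2\|_{L^{(n+2)/n}(\R^n)}\lesssim_\e\tau^{-\frac{n^2}{n+2}+\e}\|g_1\|_2\|g_2\|_2.
\end{equation}

In what follows, the exponent $C$ in a factor $\theta^{-C}$ does not depend on $\e_0$.

\begin{lemma}\label{bil}
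Let $x_0\in\{x_n=0\}$. For $i=1,2$, let $v_i$ be obtained from $u$ by a microlocal cutoff at scale $\theta$, supported within $O(\theta)$ of $(x_0,(\nu_i,0))$. Suppose that $C_1\theta\le|\nu_1-\nu_2|\le c_1$, with $C_1$ large and $c_1$ small. Then, for $2\le q\le q_c$ and $\e>0$,
\[
\|v_1v_2\|_{L^{q/2}(\R^n)}\lesssim\theta^{-C}\la^{(n-2)(\frac12-\frac1q)+\e}.
\]
\end{lemma}

\begin{proof}
The bound is trivial for $q=2$, and $q_c\le2(n+2)/n$. By H\"older's inequality it suffices to prove it with $q=2(n+2)/n$.

The function $v_i$ is negligible unless $|\nu_i|_g=1+O(\theta)$ at $x_0$. So we may assume this for both $i$. Choose coordinates as at the start of the appendix, and write $(\nu_i,0)=(\xi_{1,i},\zeta_i)$. Both covectors are within $O(\theta)$ of the graph of $p(x_0,\cdot)$. Hence $\ell=|\zeta_1-\zeta_2|$ is comparable to $|\nu_1-\nu_2|$. In particular this situation does not arise when $n=2$.

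The commutator of $P$ with a cutoff at scale $\theta$ has norm $O(\theta^{-1})$. So \eqref{duhamel} applies to $v_i$ with a loss of $\theta^{-1}$. The bicharacteristics involved are followed for time $O(\theta)$. It therefore suffices to estimate $E(t)g_1\cdot E(t)g_2$ on a cube of side $O(\theta)$ about $x_0$. Here $\|g_i\|_2=1$, and the semiclassical Fourier transform $\tilde g_i$ is supported within $O(\theta)$ of $\zeta_i$. Modulo a negligible error,
\[
E(t)g(y)=\la^{\frac{n-1}2}\int e^{i\la S(t,y,\zeta)}\alpha(t,y,\zeta)\,\tilde g(\zeta)\,d\zeta,
\]
where $\partial_tS=p(t,y,\nabla_yS)$ and $S(t_0,y,\zeta)=y\cdot\zeta$.

Use $Y=\nabla_\zeta S(t,y,\zeta_1)$ in place of $y$, and write $\zeta=\zeta_1+\ell\vartheta$. Taylor's formula gives
\[
S=S(t,y,\zeta_1)+\ell\,Y\cdot\vartheta+(t-t_0)\,\ell^2\langle\mathcal A\vartheta,\vartheta\rangle.
\]
Here $\mathcal A$ is a smooth function of $(t,Y,\ell\vartheta)$, and on our cube it equals $\frac12\partial_\zeta^2p(x_0,\zeta_1)+O(\ell)$.

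Cover the cube by $O(\theta^{-C})$ boxes of the form $t=t_0+\theta s$, $Y=Y_0+\theta\ell z$, with $(s,z)$ bounded. On each box, apart from terms that depend only on $(s,z)$ or only on $\vartheta$, the phase $\la S$ equals
\[
\tau\bigl(z\cdot\vartheta+s\langle\mathcal A\vartheta,\vartheta\rangle\bigr),\qquad\tau=\la\theta\ell^2\in[\la\theta^3,\la].
\]
If $c_1$ is small, this is a small perturbation of a model phase. If $C_1$ is large, the two $\vartheta$-supports are at distance at least $\frac12$. So \eqref{lee} applies. The Jacobians and the sum over the boxes cost only $\theta^{-C}$. We obtain the bound
\[
\theta^{-C}\la^{n-1-\frac{n^2}{n+2}+\e}=\theta^{-C}\la^{\frac{n-2}{n+2}+\e},
\]
as required.
\end{proof}

\subsection{Proof of Proposition \ref{dec}}

Divide the indices $\nu$ into $O(1)$ groups of diameter at most $c_1$. Call two indices \emph{far} if they lie in the same group and $|\nu-\nu'|\ge C_1\theta$. We argue pointwise, as in Bourgain and Guth \cite{BG}. At a given point, let $\nu_*$ maximize $|u_\nu|$ within a group. Only $O(1)$ indices of that group are not far from $\nu_*$. For the others, $|u_\nu|\le|u_\nu u_{\nu_*}|^{1/2}$. Hence, up to a negligible term,
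\[
|Ru|\lesssim\max_\nu|u_\nu|+\sum_{\nu,\nu'\text{ far}}|u_\nu u_{\nu'}|^{1/2}.
\]
There are $O(\theta^{-C})$ far pairs. It therefore suffices to show that each of them satisfies
\begin{equation}\label{far}
\|u_\nu u_{\nu'}\|_{q/2}\lesssim\theta^{-C}\la^{2\mu(q)-\kappa_1},
\end{equation}
with $\kappa_1>0$ independent of $\e_0$. The proposition then follows on taking $\e_0$ small.

Put $\e=\frac1{10}(\frac12-\frac1q)$, and define
\[
w_\nu(x',a)=Q_\nu R_au^{\la\theta}(x').
\]
Let $|a|\le\la^{-1/2-2\e}$. By Lemma \ref{trace}, the difference $u_\nu-w_\nu(\cdot,a)$ is $O(\la^{1/4-\e/8})$ in $L^2$. By \eqref{band}, both functions are $O(\la^{\mu(q_c)})$ in $L^{q_c}$. On $[2,q_c]$ the exponent $\mu(q)$ is an affine function of $1/q$. So H\"older's inequality gives
\begin{equation}\label{compare}
\|u_\nu-w_\nu(\cdot,a)\|_q\lesssim\la^{\mu(q)-\kappa_2},
\end{equation}
with $\kappa_2=\kappa_2(q)>0$.

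Cover the slab $|x_n|\le\theta/2$ above a neighborhood of $\operatorname{supp}\eta$ by $O(\theta^{-C})$ cubes of side $O(\theta)$ centered on $\{x_n=0\}$. In the rest of the slab, $w_\nu$ is negligible. After multiplication by a smooth cutoff to one of these cubes, $w_\nu$ and $w_{\nu'}$ satisfy the hypotheses of Lemma \ref{bil}. Thus
\[
\|w_\nu w_{\nu'}\|_{L^{q/2}(|x_n|\le\theta/2)}\lesssim\theta^{-C}\la^{(n-2)(\frac12-\frac1q)+\e}.
\]
By Fubini's theorem, there is some $a$ with $|a|\le\la^{-1/2-2\e}$ for which
\[
\|w_\nu(\cdot,a)\,w_{\nu'}(\cdot,a)\|_{L^{q/2}(\R^{n-1})}\lesssim\theta^{-C}\la^{\frac1q+(n-2)(\frac12-\frac1q)+3\e}=\theta^{-C}\la^{2\mu(q)-7\e}.
\]
In the last step we used $2\mu(q)=\frac12+(n-2)(\frac12-\frac1q)$. Finally, combine this with \eqref{compare} and the bound $\|u_\nu\|_q\lesssim\la^{\mu(q)}$. We obtain \eqref{far} with $\kappa_1=\min(\kappa_2,7\e)$.\qed

\end{document}
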